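\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\arcosh}{arcosh}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Stable and forced singularities of the Willmore flow]{Stable and topologically forced singularities of the Willmore flow}
\author{Claude}
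\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $L^2$-gradient flow of the Willmore energy of closed surfaces immersed in $\R^3$, and we ask whether its singularities can be avoided by perturbing the initial datum. We prove that they cannot. For a non-orientable surface, \emph{every} immersion with energy close enough to $8\pi$ becomes singular in finite time. For every closed connected surface, the sphere included, finite time singularities occur on a nonempty open set of initial data, with no symmetry assumption, and this open set is dense in $C^0$.

The main step is a structure theorem for surfaces whose Willmore gradient is bounded in $L^2$: at a point of density two, a small neck can only join tangent sheets, and only with opposite normals. As a corollary, the infimum of the Willmore energy on a non-orientable surface is $8\pi$ or $12\pi$ according to the parity of the Euler characteristic, and there is no minimizing Klein bottle in $\R^3$.
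\end{abstract}

\maketitle

\noindent{\small\textbf{MSC Codes (2020):} 53E40, 49Q10, 35B44.}

\section{Introduction}

Let $f:\Sigma\to\R^3$ be a smooth immersion of a closed surface, which need not be orientable. We denote by $A$ its second fundamental form, by $H=\operatorname{tr}A$ its mean curvature vector, by $A^\circ$ the trace-free part of $A$, and by $\mu$ the area measure. The Willmore energy
\[
\cW(f)=\frac14\int_\Sigma |H|^2\,d\mu
\]
is the analogue for surfaces of the elastic energy of a curve. Its first variation is
\[
\frac{d}{d\ep}\Big|_{0}\cW(f+\ep X)=\frac12\int_\Sigma\scal{G(f),X}\,d\mu,
\qquad G(f)=\Delta^\perp H+|A^\circ|^2H,
\]
and the Willmore flow is the fourth order equation $\partial_tf=-G(f)$. Every initial immersion $f_0$ has a unique smooth solution on a maximal interval $[0,T(f_0))$, see \cite{KS02}, and along it
\begin{equation}\label{eq:dissipation}
\frac{d}{dt}\cW(f)=-\frac12\|G(f)\|_{L^2}^2 .
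\end{equation}

For closed curves the long time behavior is established in three steps. The elastic flow exists for all times, and it sub-converges to critical points \cite{DKS02}. A \L ojasiewicz--Simon gradient inequality then turns sub-convergence into convergence, as Pozzetta proved for curves in analytic manifolds \cite{Po22}. That last step is modelled on the work of Chill, Fa\v{s}angov\'a and Sch\"atzle \cite{CFS09} on the Willmore flow. For surfaces, however, already the first step is in doubt, since $\cW$ is scale invariant and does not prevent the curvature from concentrating.

Kuwert and Sch\"atzle proved that concentration is the only obstruction to global existence \cite{KS02}, and that spheres with $\cW\le8\pi$ flow to round spheres \cite{KS04}. The same threshold works for tori of revolution \cite{DMSS24}. Above $8\pi$, Mayer and Simonett \cite{MaSi02} observed numerically the pinching of a neck in certain spheres of revolution. Blatt \cite{Bl09} proved that such flows do not converge, and M\"ader-Baumdicker and Seidel \cite{MBS25} removed the symmetry assumption from his result. These arguments are topological and do not decide whether the singular time is finite. The question is recorded as open in \cite{MBS25,DRSS26}.

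If the flow is to be used as a tool, a single singular solution is not the real obstacle, because one is usually free to perturb the initial surface. What matters is whether finite time singularities survive all small perturbations, and whether the topology alone can force them. We show that the answer to both questions is yes.

\subsection*{Main results and comments}

A closed non-orientable surface does not embed in $\R^3$, so that its energy is at least $8\pi$ by the Li--Yau inequality \cite{LY82}. Our first theorem says that no solution starting near this level is global.

\begin{thm}\label{thm:forced}
Let $\Sigma$ be a closed connected non-orientable surface. There are $\delta,C>0$, depending only on $\Sigma$, such that every immersion $f:\Sigma\to\R^3$ with $\cW(f)\le8\pi+\delta$ satisfies
\begin{equation}\label{eq:gradient}
\Area(f)\,\|G(f)\|_{L^2}\ge\delta
\end{equation}
and
\[
T(f)\le C\Area(f)^2\,\bigl(\cW(f)-8\pi\bigr)<+\infty .
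\]
If $\chi(\Sigma)$ is even, for instance if $\Sigma$ is the Klein bottle, such immersions exist.
\end{thm}

The second theorem applies to every topological type and at large energies as well. An immersion has \emph{normal crossings} if at each point of $\R^3$ the normals of the sheets through that point are linearly independent. This is a generic property. Immersions $f_j$ converge to $F$ \emph{as varifolds} if $\int\Phi(f_j,\nu_j)\,d\mu_j\to\int\Phi(F,\nu)\,d\mu$ for every compactly supported continuous function $\Phi$ on $\R^3\times\mathbb S^2$ which is even in the unit normal $\nu$. This convergence does not see small necks.

\begin{thm}\label{thm:stable}
Let $F:\Sigma_\infty\to\R^3$ be an immersion with normal crossings of a closed, possibly disconnected, surface. Assume that some component $\Sigma'$ of $\Sigma_\infty$ passes through no triple point of $F$. Let $\Sigma$ be a closed connected surface not diffeomorphic to $\Sigma_\infty$. If immersions $f_j:\Sigma\to\R^3$ converge to $F$ as varifolds and $\cW(f_j)\to\cW(F)$, then $T(f_j)\to0$.
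\end{thm}

The basic example is a pair of round spheres which cross transversally and are joined by a small neck at a point of their common circle. The hypotheses of Theorem \ref{thm:stable} are preserved by small perturbations, and this gives the following.

\begin{cor}\label{cor:open}
Let $\Sigma$ be a closed connected surface. In the space of smooth immersions $\Sigma\to\R^3$ with the $C^2$ topology, let $\cS$ be the interior of the set $\{T<+\infty\}$.
\begin{enumerate}
\item[(i)] If $\chi(\Sigma)$ is even, in particular if $\Sigma$ is orientable, then $\cS$ contains immersions with energy arbitrarily close to $8\pi$.
\item[(ii)] For every immersion $f$ of $\Sigma$ and every $\ep>0$ there is $g\in\cS$ with $\|g-f\|_{C^0}<\ep$ and $\cW(g)<\cW(f)+4\pi+\ep$.
\end{enumerate}
\end{cor}

For spheres the level $8\pi$ in (i) is optimal by \cite{KS04}. The same necks also determine the infimum of the energy on non-orientable surfaces.

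\begin{cor}\label{cor:inf}
Let $\Sigma$ be a closed connected non-orientable surface. If $\chi(\Sigma)$ is even, the infimum of $\cW$ among immersions $\Sigma\to\R^3$ is $8\pi$ and it is not attained. If $\chi(\Sigma)$ is odd, the infimum is $12\pi$.
\end{cor}

The lower bounds here, and the case of the projective plane, are classical \cite{LY82,Ku87}. Lawson's Klein bottle, a critical point with energy about $9.7\pi$, has been proposed as a minimizer among Klein bottles in $\R^3$; see \cite{Ku89} and the introduction of \cite{BHM17}. By Corollary \ref{cor:inf} it can at most minimize in its own regular homotopy class.

\begin{remark}
The gradient inequality of \cite{Po22} has the form $|E-E_\infty|^{1-\theta}\le C\|\nabla E\|$ with $\theta\le\frac12$, and it holds near a smooth critical point. Inequality \eqref{eq:gradient} has the same form with $\theta=1$, and it holds near the boundary of the space of immersions. The exponent $\theta=1$ is what makes the lifespan finite. Our $\delta$ comes from compactness and is not explicit. The singular data we construct are not embedded, and we do not determine the rate of blow-up.
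\end{remark}

\begin{remark}
The idea of deducing finite time blow-up from a no-neck theorem comes from the harmonic map flow, where the no-neck theorem is due to Qing and Tian \cite{QT97}. Liu and Yin \cite{LiuY15} used it for the biharmonic map flow. Necks of exact Willmore surfaces were analyzed in conformal coordinates in \cite{BR14,LR18,LiY25,LYZ24}, and our Proposition \ref{prop:neck} is close in spirit to the combination of three-circle estimates and Pohozaev identities in \cite{LiY25,LYZ24}. In those works the tangent plane may turn slowly along a neck which does not bound a disc, at a rate given by a residue. We work instead in Euclidean annuli and add up the contributions of all the sheets. These have the same sign, so none of them can turn. Bubbling at energy $8\pi$ for orientable surfaces, without any equation, is classified in \cite{SSW26}.
\end{remark}

\subsection*{Organization}
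In Section \ref{sec:linear} we explain the mechanism on the linearized equation and collect the analytic tools. In Section \ref{sec:structure} we prove the neck estimate and the structure theorem. Section \ref{sec:flow} contains the proofs of the results stated above. Appendix \ref{app:pohozaev} contains the proof of the Pohozaev identity, and Appendix \ref{app:necks} the construction of the initial data.

\section{The linearized problem: outline of the proof and analytic tools}\label{sec:linear}

From now on immersions are smooth and proper, and their domains have no boundary. We write $x=x^\top+x^\perp$ for the position vector and its tangential and normal parts. Integrals and areas over a set $E\subset\R^3$ are taken over $f^{-1}(E)$. We put $B_r=B_r(0)$ and
\[
\Theta(y,r)=\frac{\mu(B_r(y))}{\pi r^2},
\]
also for varifolds. The \emph{density} at $y$ is the limit of this area ratio as $r\to0$. The dilation $f\mapsto f/r$ preserves $\int|A|^2$ and $\int|H|^2$, and it multiplies $\|G\|_{L^2}$ by $r^2$.

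\subsection{Biharmonic necks}

We begin with the picture behind the proof. Suppose that two sheets cross at an angle $\beta$ and are joined by a catenoid of size $\la$. The ends of a catenoid are parallel, so the tangent planes have to turn between the scales $\la$ and $1$. The linearization of $G=0$ at a plane is the biharmonic equation, and the solution which describes this turning is $\ell(z)\log|z|$ with $\ell$ linear. Its energy is of order $\beta^2/\log(1/\la)$. This is small, so that the flow has almost no energy to spend. On the other hand the energy decreases if one shrinks the catenoid, which is a deformation supported in a tiny ball, and so $\|G\|_{L^2}$ is large. By \eqref{eq:dissipation} this situation cannot last. In a non-orientable surface close to $8\pi$ some turning is always present.

The variation which shrinks the catenoid is a localized dilation, and it is computed by the next identity. Here $\nabla$ and $\Delta$ are taken on the surface.

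\begin{lemma}\label{lem:pohozaev}
For every immersion and every $\phi\in C_c^\infty(\R^3)$,
\[
\int\phi\scal{G,x}\,d\mu=\int\Bigl(\scal{H,x}\Delta\phi-2\scal{H,A(\nabla\phi,x^\top)}+\frac12|H|^2\scal{\nabla\phi,x^\top}\Bigr)d\mu .
\]
\end{lemma}

The proof is in Appendix \ref{app:pohozaev}. Fix a radial function $\phi$ which equals $1$ on $B_1$ and is supported in $B_2$. For $m\in\{1,2\}$ let $\Omega_m$ be the connected $m$-fold cover of $\R^2\setminus\{0\}$. On the graph of a small function $v$ on $\Omega_m$, the right hand side above is to leading order
\[
Q(v)=\int_{\Omega_m}\Bigl((v-z\cdot\nabla v)\,\Delta v\,\Delta\phi-2\Delta v\,\nabla^2v(\nabla\phi,z)+\frac12(\Delta v)^2\,z\cdot\nabla\phi\Bigr)dz .
\]

\begin{lemma}\label{lem:liouville}
Let $v$ be biharmonic on $\Omega_m$, with $|v-z\cdot\nabla v|\le|z|^{3/4}+|z|^{5/4}$. Then $v=\ell_0(z)+\ell(z)\log|z|$ for linear functions $\ell_0,\ell$, and $Q(v)=2\pi m|\nabla\ell|^2$.
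\end{lemma}

\begin{proof}
Use polar coordinates $(r,\theta)$ and expand $v$ in the modes $e^{ik\theta}$, $k\in\frac1m\mathbb Z$. Each coefficient is a combination of $r^{\pm k}$ and $r^{2\pm k}$, with an additional factor $\log r$ when two exponents coincide. All exponents lie in $\frac12\mathbb Z$, so only the exponent $1$ is compatible with the bound both at $0$ and at infinity. It occurs only for $|k|=1$, as a double root. This gives the form of $v$.

Now $\Delta v=2\ell/r^2$, $v-z\cdot\nabla v=-\ell$ and $\partial_r^2v=\ell/r^2$. Writing $\phi$ as a function of $s=\log r$, the integrand of $Q$ is $-2(\phi''+\phi')\ell^2/r^4$. Hence $Q(v)=-2\pi m|\nabla\ell|^2\int(\phi''+\phi')\,ds=2\pi m|\nabla\ell|^2$.
\end{proof}

\subsection{Monotonicity and compactness}

Simon's monotonicity formula \cite{Si93} (see also the appendix of \cite{KS04}) states that
\[
\gamma(\rho)-\gamma(\sigma)=\int_{B_\rho\setminus B_\sigma}\Bigl|\frac H4+\frac{x^\perp}{|x|^2}\Bigr|^2d\mu,
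\qquad
\gamma(r)=\pi\Theta(0,r)+\int_{B_r}\Bigl(\frac{|H|^2}{16}+\frac{\scal{x,H}}{2r^2}\Bigr)d\mu,
\]
for $\sigma<\rho$, and likewise for any other center. If $\kappa=\|H\|_{L^2(B_\rho)}\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:mono}
\Theta(0,\sigma)+\frac1\pi\int_{B_\rho\setminus B_\sigma}\Bigl|\frac H4+\frac{x^\perp}{|x|^2}\Bigr|^2d\mu\le\Theta(0,\rho)+C\kappa\bigl(1+\Theta(0,\rho)\bigr).
\end{equation}
In particular, if $\int|H_j|^2\to0$ locally, then varifold convergence implies local Hausdorff convergence of the supports. For a stationary varifold $\Theta(0,r)$ is nondecreasing, and it is constant only if $x^\perp=0$. For closed surfaces the formula and the Gauss--Bonnet theorem give
\begin{equation}\label{eq:closed}
\pi\,\#f^{-1}(0)+\int\Bigl|\frac H4+\frac{x^\perp}{|x|^2}\Bigr|^2d\mu=\frac{\cW}4,
\qquad \Theta\le C\cW,
\qquad \int|A|^2d\mu=4\cW-4\pi\chi(\Sigma).
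\end{equation}
If the surface is also connected, then $\diam^2\le C\,\cW\Area$ by \cite[Lemma 1.1]{Si93}.

We shall use two results of Allard \cite{Al72}. Integral varifolds with locally bounded area and with $H$ locally bounded in $L^2$ subconverge to an integral varifold. Moreover, there is $\ep_1\in(0,1)$ such that a stationary integral varifold is a smooth surface of multiplicity one near any point of its support with density at most $1+\ep_1$.

The next lemma is a variant of the curvature estimates in \cite{KS01}.

\begin{lemma}\label{lem:reg}
\begin{enumerate}
\item[(i)] Let $u$ be a smooth function on a bounded domain $\Omega\subset\R^2$ with $|\nabla u|\le1$ and $|\nabla^2u|\le K$, and let $G$ refer to its graph. For $\Omega'\Subset\Omega$,
\[
\|u\|_{C^{2,1/2}(\Omega')}\le C(K,\Omega,\Omega')\bigl(\|u\|_{C^2(\Omega)}+\|G\|_{L^2}\bigr).
\]
\item[(ii)] There are universal constants $\ep_0\in(0,1)$ and $C$ such that, if $\int_{B_r(y)}|A|^2d\mu\le\ep_0$ and $r^2\|G\|_{L^2(B_r(y))}\le1$, then $|A|\le C/r$ in $B_{r/2}(y)$.
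\end{enumerate}
\end{lemma}

\begin{proof}
(i) The scalar mean curvature $h$ solves $\Delta_gh+|A^\circ|^2h=\scal{G,\nu}$, where the induced metric $g$ is Lipschitz and $A^\circ$ is bounded. The interior $W^{2,2}$ estimate bounds $h$ in $C^{1/2}$ by $C(\|h\|_{L^2}+\|G\|_{L^2})$. The Schauder estimate for $g^{ab}\partial_{ab}u=\sqrt{1+|\nabla u|^2}\,h$ concludes.

(ii) Let $r=1$ and $y=0$. Suppose that the maximum of $(1-|x|)|A|$ is at least $2$, and that it is attained at $p$. Rescale so that $|A|(p)=1$. Then $|A|\le2$ in the unit ball about $f(p)$, and $\|G\|_{L^2}\le1$ there. Near $p$ the surface is a graph over a disc of universal radius, to which (i) applies. Hence $|A|\ge\frac12$ on a smaller disc of universal radius, which is impossible if $\ep_0$ is small.
\end{proof}

Suppose now that immersions $f_j$ converge to a varifold $M$, that $\int|A_j|^2d\mu_j\le\Lambda$, and that $\|G_j\|_{L^2}$ is bounded on compact subsets of an open set $U$. We always pass to a subsequence for which the measures $|A_j|^2\mu_j$ converge. The \emph{concentration set} $S\subset U$ is the finite set of atoms of the limit measure with mass at least $\ep_0$. Near any point of $U\setminus S$ the curvature and the area are bounded, so the surfaces consist of a bounded number of graphs. By Lemma \ref{lem:reg}(i) these graphs subconverge in $C^2$. Thus in $U\setminus S$ the varifold $M$ is locally a finite sum of $C^2$ graphs, and $\int_{U\setminus S}|A_M|^2\le\Lambda$.

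\section{Almost critical surfaces at points of density two: neck estimate and structure theorem}\label{sec:structure}

\subsection{The neck estimate}

Away from the origin we put
\[
\om=|x|\,|A|+\frac{|x^\perp|}{|x|}.
\]
This quantity is invariant under dilations and vanishes on planes through the origin.

\begin{prop}\label{prop:neck}
There are universal constants $\eta_0,C>0$ with the following property. Let $0<a<b$ and $0<\eta\le\eta_0$, and suppose that an immersion satisfies
\[
\Theta(0,r)\le\tfrac52\ \text{ for }a\le r\le b,\qquad
b^2\|G\|_{L^2(B_b)}\le\eta^2,\qquad
\om\le\eta\ \text{ on }\{a\le|x|\le b\}.
\]
Then $\om\le C\eta\,w(|x|)$ on $\{a\le|x|\le b\}$, where $w(r)=(r/b)^{1/4}+(a/r)^{1/4}$. In particular
\[
\int_{\{a\le|x|\le b\}}\frac{\om}{|x|^2}\,d\mu\le C\eta .
\]
\end{prop}

\begin{proof}
The second assertion follows from the first by summing over dyadic annuli. If the first fails, there is a sequence of examples with $\eta_j\to0$ and $K_j=\max\om/(\eta_jw_j)\to\infty$. Let the maximum be attained at $p_j$, and rescale so that $|f_j(p_j)|=1$. Put
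\[
\tau_j=\om(p_j)=K_j\eta_jw_j(1)\le\eta_j .
\]
Then $w_j(1)\to0$, so $a_j\to0$ and $b_j\to\infty$. By the choice of $p_j$, and since $b_j^{-1}\le w_j(1)$,
\begin{equation}\label{eq:normalized}
\om\le\tau_j\max\bigl(|x|^{1/4},|x|^{-1/4}\bigr)\ \text{ on }\{a_j\le|x|\le b_j\},
\qquad
\|G_j\|_{L^2(B_{b_j})}\le\frac{\tau_j^2}{K_j^2}.
\end{equation}

As $\om<1$, the function $|x|$ has no critical points on $\{a_j\le|x|\le b_j\}$. Each component of this set is therefore an annulus which meets every sphere $|x|=r$, $a_j\le r\le b_j$, in one closed curve. For each component choose a point on the unit sphere, and let $P$ be the plane through the origin parallel to the tangent plane there. Fix $R>1$. In $\{1/R\le|x|\le R\}$ the component has bounded intrinsic diameter, because area and curvature are bounded in a larger annulus. By \eqref{eq:normalized}, its tangent planes there are within $C_R\tau_j$ of $P$. Since $|x^\perp|\le C_R\tau_j$, also its distance from $P$ is at most $C_R\tau_j$. Hence it projects onto an annulus in $P$ as a covering. The area bound shows that the degrees of all components add up to at most $2$.

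Along a subsequence we thus have one or two components, of fixed degrees $m_i$. They are graphs of functions $u_j^i$ on domains exhausting $\Omega_{m_i}$, and $v_j^i=u_j^i/\tau_j$ is locally bounded in $C^2$. By Lemma \ref{lem:reg}(i) and \eqref{eq:normalized} we may assume that $v^i_j\to v^i$ in $C^2_{\rm loc}$. Dividing the equation $\Delta_gh+|A^\circ|^2h=\scal{G,\nu}$ by $\tau_j$ and passing to the limit in distributions, we find $\Delta^2v^i=0$. Moreover
\begin{equation}\label{eq:limitomega}
\frac{\om}{\tau_j}\longrightarrow|z|\,|\nabla^2v^i|+\frac{|v^i-z\cdot\nabla v^i|}{|z|}
\end{equation}
locally uniformly. By \eqref{eq:normalized} and Lemma \ref{lem:liouville}, $v^i=\ell^i_0+\ell^i\log|z|$.

Now apply Lemma \ref{lem:pohozaev} with the radial function $\phi$ fixed in Section \ref{sec:linear}, and divide by $\tau_j^2$. The left hand side tends to zero by \eqref{eq:normalized}, as $\mu_j(B_2)$ is bounded. The right hand side only involves the annulus $\{1\le|x|\le2\}$ and tends to $\sum_iQ(v^i)$. Therefore
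\[
\sum_i2\pi m_i|\nabla\ell^i|^2=0 .
\]
Thus every $v^i$ is linear and the limit in \eqref{eq:limitomega} vanishes. This contradicts $\om(p_j)=\tau_j$.
\end{proof}

\subsection{Catenoids and their axes}

\begin{defn}
A sequence of immersions $f_j$ is \emph{admissible} if $\int|A_j|^2d\mu_j$ is bounded and, for every $R>0$,
\[
\int_{B_R}|H_j|^2d\mu_j\to0,\qquad\|G_j\|_{L^2(B_R)}\to0,\qquad\limsup_j\Theta_j(0,R)\le2 .
\]
A \emph{rescaling} of $f_j$ is a sequence $(f_j-y_j)/r_j$ with $y_j$ and $r_j$ bounded. A \emph{bubble} is a sequence $(y_j,\la_j)$, with $y_j$ bounded and $\la_j\to0$, such that $(f_j-y_j)/\la_j$ converges to a catenoid whose waist is a unit circle centered at the origin.
\end{defn}

By \eqref{eq:mono}, an admissible sequence satisfies $\limsup_j\Theta_j(y_j,r_j)\le2$ whenever $y_j$ and $r_j$ are bounded. Hence its rescalings are admissible, and its limits are stationary integral varifolds with all area ratios at most $2$.

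\begin{lemma}\label{lem:class}
Let $M$ be a stationary integral varifold in $\R^3$ with all area ratios at most $2$. Suppose that outside a finite set $S$ it is locally a finite sum of minimal graphs, with $\int|A_M|^2<\infty$, and that it has density $2$ at the points of $S$.

If $M$ has density $2$ at some point $y$, then it is the sum of two planes through $y$, possibly equal. Otherwise $M$ is empty, a plane, two parallel planes, or a catenoid.
\end{lemma}

\begin{proof}
In the first case $\Theta(y,r)$ is constant, so $(x-y)^\perp=0$ on every sheet. Differentiating gives $A(x-y,\cdot)=0$, and since $H=0$ we get $A=0$. So $M$ is a sum of planes through $y$, and there are two of them.

In the second case $M$ is a properly embedded minimal surface of finite total curvature. Each of its ends contributes $1$ to the area ratio at infinity, so there are at most two. A component with one end is a plane, by monotonicity. A connected complete minimal surface in $\R^3$ with finite total curvature and two embedded ends is a catenoid, by Schoen's theorem \cite{Sc83}.
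\end{proof}

\begin{lemma}\label{lem:bubble}
Let an admissible sequence converge to $M$, and let $y$ be a concentration point. Then a subsequence has a bubble $(y_j,\la_j)$ with $y_j\to y$, and $M$ is the sum of two planes through $y$.
\end{lemma}

\begin{proof}
Since area ratios are bounded, the curvature blows up near $y$. Choose $\sigma_j\to0$ so slowly that the maximum of $(\sigma_j-|x-y|)|A_j|$ tends to infinity. Rescale at a maximum point so that $|A|=1$ there. The new sequence is admissible and has $|A|\le2$ on balls exhausting $\R^3$. It subconverges in $C^2$ to a non-flat limit, which is a catenoid by Lemma \ref{lem:class}. Adjusting center and scale we obtain a bubble.

The area ratio of a catenoid tends to $2$ at infinity, so \eqref{eq:mono} shows that $M$ has density $2$ at $y$. This holds at every concentration point, and Lemma \ref{lem:class} applies to $M$.
\end{proof}

In particular, convergence of an admissible sequence to a catenoid is always in $C^2_{\rm loc}$. The next proposition says that a catenoid determines the tangent planes at all larger scales.

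\begin{prop}\label{prop:axis}
Let $(y_j,\la_j)$ be a bubble of an admissible sequence, and let $n$ be a unit vector along the axis of the catenoid. If $r_j$ is bounded and $r_j/\la_j\to\infty$, then $(f_j-y_j)/r_j$ converges to the plane $n^\perp$ with multiplicity two.
\end{prop}

\begin{proof}
We may assume that $y_j=0$. Fix $\zeta\in C_c^\infty((1,2))$ with $\int_{\R^2}\zeta(|z|)\,dz=1$, and put
\[
\Pi_j(r)=\frac1{r^2}\int\zeta\Bigl(\frac{|x|}r\Bigr)N\,d\mu_j,\qquad N=\nu\otimes\nu .
\]
Applying the divergence theorem to the entries of $\zeta(|x|/r)N$ times $x$, we get
\[
r\,\Pi_j'(r)=-\frac1{r^2}\int\Bigl(2\zeta+\frac{|x|}r\zeta'\Bigr)N\,d\mu_j
=\frac1{r^2}\int\Bigl(\zeta\,\nabla_{x^\top}N+\zeta\scal{H,x}N-\zeta'\frac{|x^\perp|^2}{r|x|}N\Bigr)d\mu_j .
\]
The last integrand is bounded by $C\om$. Hence, for $a\le r$,
\begin{equation}\label{eq:Pi}
|\Pi_j(r)-\Pi_j(a)|\le C\int_{\{a\le|x|\le2r\}}\frac{\om}{|x|^2}\,d\mu_j .
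\end{equation}
Choose $a_j\le r_j$ such that $a_j/\la_j\to\infty$ so slowly that $\Pi_j(a_j)\to2\,n\otimes n$. We claim that the right hand side of \eqref{eq:Pi}, with $a=a_j$ and $r=r_j$, tends to zero.

Consider the annuli $E_k=\{2^ka_j\le|x|\le2^{k+1}a_j\}$ with $a_j\le2^ka_j\le2r_j$. Pick one of them for each $j$ and rescale it to unit size. The origin is a concentration point of the rescaled sequence, so by Lemma \ref{lem:bubble} any limit is a sum of two planes through the origin. Thus $\om\to0$ locally uniformly away from the finitely many concentration points. Near those in the annulus, $\om$ is bounded in $L^2$ and the area is small. Since the choice of the annuli was arbitrary, we obtain two facts. First,
\[
\max_k\int_{E_k}\frac{\om}{|x|^2}\,d\mu_j\to0 .
\]
Second, for fixed $\eta\le\eta_0$ and large $j$, the inequality $\sup_{E_k}\om>\eta$ implies that $\int|A_j|^2\ge\ep_0/2$ on $E_{k-1}\cup E_k\cup E_{k+1}$. The number of such $k$ is bounded by some $L$ independent of $j$ and $\eta$. The other annuli form at most $L+1$ consecutive strings, and Proposition \ref{prop:neck} applies to each string when $j$ is large. So the integral in \eqref{eq:Pi} is at most $C(L+1)\eta+o(1)$, and the claim follows.

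Any limit of $f_j/r_j$ is a sum of two planes through the origin. Their normals satisfy $n_1\otimes n_1+n_2\otimes n_2=\lim\Pi_j(r_j)=2\,n\otimes n$, so both planes are $n^\perp$.
\end{proof}

\subsection{Structure at a concentration point}

We say that an immersion is \emph{folded} in a ball $B$ if $f^{-1}(\overline B)$ is a compact surface with exactly two boundary circles $\Gamma_1,\Gamma_2$, and carries a continuous unit normal such that
\begin{equation}\label{eq:folded}
\scal{\nu(p_1),\nu(p_2)}<0\qquad\text{for all }p_1\in\Gamma_1,\ p_2\in\Gamma_2 .
\end{equation}

\begin{prop}\label{prop:folded}
Let an admissible sequence converge to $M$, with concentration set $\{0\}$. Then $M$ is a plane with multiplicity two and, along a subsequence, $f_j$ is folded in $B_1$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:bubble} there is a bubble, and the centers of every bubble tend to $0$. By Proposition \ref{prop:axis} with $r_j=1$, we have $M=2P$ for a plane $P=n^\perp$, and every bubble has axis $n$. Let $\pr$ be the orthogonal projection onto $P$.

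Call two bubbles \emph{separate} if $|y_j-y_j'|/(\la_j+\la_j')\to\infty$. Separate bubbles carry definite amounts of $\int|A_j|^2$ in disjoint balls. We can therefore choose a subsequence and pairwise separate bubbles $(y^i_j,\la^i_j)$, $i=1,\dots,k$, with $k$ maximal among all subsequences. We claim that there is $R\ge2$ such that, for large $j$, the following hold at every point of the surface in $B_3$:
\begin{enumerate}
\item[(a)] if $|x-y_j^i|\ge R\la_j^i$ for an index $i$, then $|\pr(x-y_j^i)|\ge\frac12|x-y_j^i|$;
\item[(b)] if $|x-y_j^i|\ge R\la_j^i$ for all $i$, then $\scal{\nu,n}\ne0$.
\end{enumerate}
If (a) failed for every $R$, rescaling about $y^i_j$ by $|x-y^i_j|$ would contradict Proposition \ref{prop:axis} and the convergence of the supports.

If (b) failed for every $R$, a subsequence would have points $x_j$ with $\scal{\nu,n}=0$ and $|x_j-y_j^i|/\la_j^i\to\infty$ for all $i$. Let $r_j=\min_i|x_j-y_j^i|$, attained say at $i=1$. By Proposition \ref{prop:axis}, $(f_j-y_j^1)/r_j$ converges to $2P$. The convergence is not in $C^1$ near the limit of $(x_j-y_j^1)/r_j$, which is therefore a concentration point. Lemma \ref{lem:bubble} then gives a bubble of size $o(r_j)$ at distance $o(r_j)$ from $x_j$. It is separate from the other $k$, against maximality. The claim is proved.

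Let $D\subset P$ be the closed disc of radius $2$ about the origin, and let $Z$ be the part of the surface in $B_3$ which projects into $D$. It is compact for large $j$. Let $D^i\subset P$ be the open disc of radius $R\la_j^i$ about $\pr(y_j^i)$. By (a) and separation, these discs have disjoint closures. Again by (a), the part of $Z$ over $\overline{D^i}$ lies within $2R\la^i_j$ of $y_j^i$, so it is a small perturbation of a piece of catenoid with axis $n$. It is an annulus, each of its two boundary circles projects bijectively onto $\partial D^i$, and for a continuous unit normal on it $\scal{\nu,n}$ has opposite signs on the two circles.

By (b), the rest of $Z$ is a covering of $D\setminus\bigcup_iD^i$. This covering has degree two and is trivial over every $\partial D^i$, hence it is trivial. Choose $\nu$ with $\scal{\nu,n}>0$ on one sheet and $\scal{\nu,n}<0$ on the other. This normal extends across each catenoid. Near $\partial B_1$ the two sheets converge to $P$ in $C^2$, and \eqref{eq:folded} follows.
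\end{proof}

We can now prove the structure theorem.

\begin{thm}\label{thm:structure}
Let immersions $f_j$ converge to a varifold $M$, with $\int|A_j|^2d\mu_j$ bounded and $\|G_j\|_{L^2}$ bounded near a concentration point $y$. Assume that $M$ has density at most $2$ at $y$ and that
\begin{equation}\label{eq:noconc}
\lim_{r\to0}\limsup_{j\to\infty}\int_{B_r(y)}|H_j|^2d\mu_j=0 .
\end{equation}
Then:
\begin{enumerate}
\item[(i)] every tangent cone of $M$ at $y$ is a plane with multiplicity two;
\item[(ii)] for every small enough $r$, the immersion $f_j$ is folded in $B_r(y)$ for all large $j$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $r_k\to0$ be such that $(M-y)/r_k$ converges. If $j_k\to\infty$ fast enough, then $(f_{j_k}-y)/r_k$ has the same limit. It is admissible, by the hypotheses and the scaling of $\|G\|_{L^2}$. Its concentration set is $\{0\}$, because $f_j$ converges in $C^2$ in a punctured neighborhood of $y$, where $|A_M|^2$ is integrable. Proposition \ref{prop:folded} gives (i).

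If (ii) were false, we could choose $r_k$ and $j_k$ as above so that $f_{j_k}$ is not folded in $B_{r_k}(y)$. This contradicts the same proposition.
\end{proof}

\section{Finite time singularities}\label{sec:flow}

\subsection{Necks between transversal sheets}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Suppose that $T(f_j)>T_0>0$ along a subsequence, and denote the flows by $f_j(t)$. By \eqref{eq:dissipation} and \eqref{eq:closed}, their area ratios and $\int|A|^2$ are uniformly bounded.

Let $\Phi(x,\nu)$ be smooth, compactly supported and even in $\nu$. Writing the velocity locally as $V\nu$, we have $\partial_t\nu=-\nabla V$ and $\partial_t\,d\mu=-V\scal{H,\nu}\,d\mu$. After one integration by parts,
\begin{equation}\label{eq:firstorder}
\Bigl|\frac d{dt}\int\Phi\,d\mu\Bigr|\le C_\Phi\int_{B_R}|G|\,(1+|A|)\,d\mu\le C_\Phi\|G\|_{L^2},
\end{equation}
where $R$ depends on the support of $\Phi$.

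Since $F$ has normal crossings, there is $X\in C_c^\infty(\R^3,\R^3)$ whose normal part equals the mean curvature vector on every sheet of $F$. Indeed, locally this is a linear system with independent rows, and local solutions can be glued by a partition of unity. For a closed immersion $f$ define
\[
\cC(f)=-\int\Bigl(\frac12\dive_\Sigma X+\frac14|X^\perp|^2\Bigr)d\mu .
\]
This is an integral of the type in \eqref{eq:firstorder}, and by the divergence theorem
\begin{equation}\label{eq:calibration}
\cW(f)-\cC(f)=\frac14\int|H-X^\perp|^2d\mu\ge0,
\end{equation}
with equality for $F$. Hence $e_j=\cW(f_j(0))-\cC(f_j(0))\to0$. Put $D_j(t)=\int_0^t\|G_j\|_{L^2}^2$. By \eqref{eq:dissipation}, \eqref{eq:calibration} and \eqref{eq:firstorder},
\[
\frac12D_j(t)\le\cW(f_j(0))-\cC(f_j(t))\le e_j+C\sqrt{t\,D_j(t)},
\]
so that $D_j(t)\le4e_j+Ct$. Therefore there are times $t_j\le e_j+1/j$ such that $\hat f_j=f_j(t_j)$ satisfies $\|G(\hat f_j)\|_{L^2}\le C$.

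By \eqref{eq:firstorder}, $\hat f_j$ converges to $F$ as varifolds. Since $\cW(\hat f_j)\le\cW(f_j(0))$, it follows from \eqref{eq:calibration} that $\int|H-X^\perp|^2\to0$ along $\hat f_j$. Thus \eqref{eq:noconc} holds at every point. At a point of $F(\Sigma')$ the tangent cone of $F$ is one plane or two distinct planes. By Theorem \ref{thm:structure}(i), no such point is a concentration point.

Near each point of $F(\Sigma')$, then, $\hat f_j$ consists of graphs converging in $C^2$. The sheets of $F$ are transversal and have multiplicity one, so exactly one graph converges to each sheet. The graphs which converge to sheets of $\Sigma'$ fit together into a normal graph over $F|_{\Sigma'}$. This is a closed surface diffeomorphic to $\Sigma'$, and it is all of $\Sigma$ because $\Sigma$ is connected. Passing to the limit gives $\Sigma_\infty=\Sigma'$, which contradicts the hypothesis.
\end{proof}

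\subsection{The gradient inequality for non-orientable surfaces}

\begin{prop}\label{prop:gradient}
For every closed connected non-orientable surface $\Sigma$ there is $\delta\in(0,1)$ such that \eqref{eq:gradient} holds for all immersions of $\Sigma$ with $\cW\le8\pi+\delta$.
\end{prop}

\begin{proof}
Otherwise there are immersions $f_j$ with $\cW(f_j)\to8\pi$ and $\Area(f_j)\|G(f_j)\|_{L^2}\to0$. We shall show that $\Sigma$ is orientable. Normalize $f_j$ so that it has diameter $1$ and a double point at the origin. By \eqref{eq:closed} the origin has exactly two preimages. The area is bounded from below, so $\|G(f_j)\|_{L^2}\to0$.

\medskip
\emph{Step 1: inversion.} Let $I(x)=x/|x|^2$ and $g_j=I\circ f_j$, defined on $\Sigma\setminus f_j^{-1}(0)$. Under inversion the measure $|A^\circ|^2d\mu$ and the function $|x^\perp|/|x|$ are invariant, while
\[
d\mu_g=|f|^{-4}d\mu_f,\qquad
|H_g|=|f|^2\Bigl|H_f+\frac{4f^\perp}{|f|^2}\Bigr|,\qquad
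|G(g)|=|f|^6|G(f)| .
\]
Using \eqref{eq:closed} and $|g_j|\ge1$, we see that $g_j$ satisfies
\begin{equation}\label{eq:inverted}
\int|H|^2d\mu\to0,\qquad\int|A|^2d\mu\le C,\qquad\int|x|^4|G|^2d\mu\le\|G(f_j)\|_{L^2}^2\to0 .
\end{equation}
All three integrals are invariant under dilations about the origin. The area ratio of $g_j$ tends to $2$ at infinity, so by \eqref{eq:mono} all its area ratios are at most $2+o(1)$.

Let $R_j\ge1$ be the supremum of the radii $r$ with $\Theta_{g_j}(0,r)\le1+\ep_1$. Replace $g_j$ by $g_j/R_j$ and $f_j$ by $R_jf_j$. Then \eqref{eq:inverted} and $\|G(f_j)\|_{L^2}\to0$ still hold. Along a subsequence $g_j$ converges to a stationary integral varifold $N$, with
\[
\Theta_N(0,1)\le1+\ep_1\le\Theta_N(0,2).
\]
By \eqref{eq:inverted} and Theorem \ref{thm:structure}(i), the concentration points in $\R^3\setminus\{0\}$ have density $2$. Near the origin $N$ is smooth with multiplicity one, or empty, by Allard's theorem. So Lemma \ref{lem:class} applies. As $\Theta_N(0,2)>1$, the varifold $N$ is a catenoid or a sum of two planes.

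\medskip
\emph{Step 2: the surface $g_j$ near the origin.} We claim that there is $\sigma>0$ such that $|x||A|<1$ on $g_j$ in $\overline B_\sigma$ for all large $j$. If not, a subsequence has points $p_j$ with $s_j=|g_j(p_j)|\to0$ and $s_j|A|(p_j)\ge1$. The sequence $g_j/s_j$ satisfies \eqref{eq:inverted}, and by \eqref{eq:mono} its limit has all area ratios at most $1+\ep_1$. As in Step 1, it has no concentration points away from the origin and its limit is a plane. Then $s_j|A|(p_j)\to0$, a contradiction.

Where $|x||A|<1$, the function $|x|^2$ is strictly convex on the surface, so its critical points are nondegenerate minima. Decrease $\sigma$ so that $\partial B_\sigma$ is transversal to $N$ and $\overline B_\sigma$ contains no point of density $2$. Then $g_j^{-1}(\overline B_\sigma)=\{|f_j|\ge1/\sigma\}$ is a disjoint union of discs, possibly empty.

\medskip
\emph{Step 3: the limit of $f_j$.} The immersions $f_j$ converge to $M=I(N)$, since their area ratios are bounded near the origin. The tangent cone of $M$ at the origin is the tangent cone of $N$ at infinity, and $M$ has density at most $2$ everywhere. We check \eqref{eq:noconc}. By \eqref{eq:closed}, $H+4x^\perp/|x|^2\to0$ in $L^2$ along $f_j$. This gives \eqref{eq:noconc} at all points $y\ne0$. At the origin, \eqref{eq:mono} applied to $g_j$ gives
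\[
\int_{B_r}\frac{|x^\perp|^2}{|x|^4}\,d\mu_{f_j}=\int_{\{|x|>1/r\}}\frac{|x^\perp|^2}{|x|^4}\,d\mu_{g_j}\le\pi\bigl(2-\Theta_N(0,1/r)\bigr)+o(1),
\]
and $\Theta_N(0,1/r)\to2$ as $r\to0$. Hence Theorem \ref{thm:structure} applies at every point of the concentration set $S$ of $f_j$. Fix $r$ small. For large $j$, the immersion $f_j$ is folded in $B_r(y)$ for every $y\in S$.

\medskip
\emph{Step 4: orientation.} Suppose that a unit normal is given outside one of these balls, and that it satisfies \eqref{eq:folded} on the two boundary circles. Up to a global sign it agrees there with the normal of the folded piece, so it extends across the ball. A unit normal also extends across any disc. There are two cases.

Assume first that $N$ is a catenoid or the sum of two distinct planes. Then $S\subset\{0\}$ by Theorem \ref{thm:structure}(i). In $\{r\le|x|\le1/\sigma\}$ the surface $f_j$ is a normal graph over the orientable immersed surface $M$, and in $\{|x|\ge1/\sigma\}$ it consists of discs, by Step 2. If $0\notin S$, the curvature is bounded near the origin, and $f_j^{-1}(\overline B_r)$ consists of discs by the same convexity argument. So $\Sigma$ is orientable. If $0\in S$, the two ends of $N$ are parallel. Then $N$ has a unit normal with opposite limits on its ends: this is automatic for the catenoid, and a matter of choice for two planes. The differential of $I$ is a multiple of the reflection which reverses $x$, and $x^\perp/|x|\to0$ along the ends. Hence the corresponding normal of $f_j$ satisfies \eqref{eq:folded} on $\partial B_r$, and $\Sigma$ is again orientable.

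Assume now that $N$ is a plane with multiplicity two. It misses the origin by Step 1, so $M$ is a round sphere with multiplicity two, and $|f_j|<1/\sigma$ for large $j$. Outside the balls $B_r(y)$, $y\in S$, the surface is a double covering of a sphere with holes. It is trivial over the boundary of each hole, because a folded piece has two boundary circles, and hence it is trivial. Give one sheet the outer normal and the other sheet the inner normal. Then \eqref{eq:folded} holds at each ball, and $\Sigma$ is orientable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forced}]
Take $\delta$ from Proposition \ref{prop:gradient}, and let $a(t)$ be the area of the flow starting from $f$. The energy stays in $[8\pi,8\pi+\delta]$. So \eqref{eq:gradient} holds at all times, and
\[
\int_0^{T(f)}\|G\|_{L^2}^2\,dt\le2\bigl(\cW(f)-8\pi\bigr)\le2\delta .
\]
Moreover $|a'|\le\|H\|_{L^2}\|G\|_{L^2}\le C\delta^{-1}a\,\|G\|_{L^2}^2$, and therefore $a(t)\le Ca(0)$. Using \eqref{eq:gradient} once more,
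\[
2\bigl(\cW(f)-8\pi\bigr)\ge\int_0^{T(f)}\frac{\delta^2}{a(t)^2}\,dt\ge\frac{\delta^2\,T(f)}{C\,a(0)^2}.
\]
The existence of such immersions for even $\chi(\Sigma)$ is Corollary \ref{cor:examples}.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{cor:open}]
A sequence $f_j$ as in Theorem \ref{thm:stable} lies in $\cS$ for large $j$. Otherwise we could perturb infinitely many $f_j$ to immersions with $T=+\infty$, by so little in $C^2$ that the hypotheses of the theorem still hold. Now (i) follows from Corollary \ref{cor:examples}.

For (ii), perturb $f$ so that it has normal crossings. Take a small round sphere centered at a point of $f(\Sigma)$ with a single preimage. It crosses $f$ transversally and contains no triple point of the union $F$, and $\cW(F)=\cW(f)+4\pi$. Inserting one neck between the sphere and $f$ by Lemma \ref{lem:necks}, we get immersions of $\Sigma\#\mathbb S^2\cong\Sigma$ to which Theorem \ref{thm:stable} applies. They can be parametrized so as to differ from $f$ only on a small disc, which is mapped into a small ball.
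\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inf}]
For even $\chi(\Sigma)$ the infimum is $8\pi$ by \eqref{eq:closed} and Corollary \ref{cor:examples}. A minimizer would have $G=0$, against \eqref{eq:gradient}.

For odd $\chi(\Sigma)$, an immersion with normal crossings has an odd number of triple points \cite{Ba74}. Hence $\cW\ge12\pi$ for these immersions by \eqref{eq:closed}, and for all immersions by density. Conversely, the projective plane has an immersion with energy $12\pi$ \cite{Ku87}. A small perturbation of it has a curve of double points. Inserting $k$ necks along this curve by Lemma \ref{lem:necks} gives the non-orientable surface with $\chi=1-2k$, with energy as close to $12\pi$ as we wish.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:pohozaev}}\label{app:pohozaev}

For a local unit normal $\nu$ put $h=\scal{H,\nu}$ and $\psi=\scal{x,\nu}$. Both change sign with $\nu$, so the integrands below are globally defined. Differentiating, and using the Codazzi equation, we have
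\[
\nabla\psi=-\scal{A(x^\top,\cdot),\nu},\qquad
\Delta\psi+|A|^2\psi=-h-\scal{x^\top,\nabla h},\qquad
\dive x^\top=2+h\psi .
\]
Since $\scal{G,x}=\psi\,(\Delta h+|A|^2h-\frac12h^3)$, integration by parts gives
\[
\int\phi\scal{G,x}\,d\mu=\int\Bigl(h\psi\Delta\phi+2h\scal{\nabla\phi,\nabla\psi}-\phi h^2-\frac12\phi\scal{x^\top,\nabla h^2}-\frac12\phi\psi h^3\Bigr)d\mu .
\]
Furthermore
\[
-\int\phi\scal{x^\top,\nabla h^2}\,d\mu=\int\Bigl(h^2\scal{\nabla\phi,x^\top}+\phi h^2(2+h\psi)\Bigr)d\mu .
\]
After substitution the terms without derivatives of $\phi$ cancel, and the identity follows.\qed

\section{Examples of singular initial data}\label{app:necks}

The construction combines two standard devices, a logarithmic cut-off and the insertion of a catenoid.

\begin{lemma}\label{lem:necks}
Let $F$ be an immersion with $F(p_1)=F(p_2)=y$ and $p_1\ne p_2$, and let $\nu_1,\nu_2$ be unit normals defined near $p_1,p_2$. For every $\ep>0$ one can remove two arbitrarily small discs around $p_1,p_2$ and insert an annulus, so that the result is a smooth immersion with the following properties. The annulus lies in $B_\ep(y)$, its area and its Willmore energy are less than $\ep$, and it carries a unit normal which extends both $\nu_1$ and $\nu_2$.
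\end{lemma}

\begin{proof}
Let $y=0$, $n_i=\nu_i(p_i)$ and $P_i=n_i^\perp$. Fix a smooth function $\xi$ with $\xi=0$ on $[0,1]$ and $\xi=1$ on $[2,\infty)$. Near $p_i$ the surface is the graph over $P_i$ of a function $u_i=O(|z|^2)$. Replace $u_i$ by $\xi(|z|/\sigma)u_i$. The second derivatives stay bounded, so the modified region has area and energy $O(\sigma^2)$. Both sheets are now flat for $|z|\le\sigma$.

Next let $R(t)$ be a smooth path of rotations, equal to the identity for $t\le0$ and constant for $t\ge1$, with $R(1)n_2=-n_1$. Replace the flat disc in $P_2$ by
\[
z\longmapsto R\Bigl(\frac1L\log\frac\sigma{|z|}\Bigr)z,\qquad z\in P_2,\ |z|\le\sigma .
\]
The differential of this map is $R+O(1/L)$. Its second derivatives are $O(1/(L|z|))$, and they vanish for $|z|\le\rho=\sigma e^{-L}$. For large $L$ it is therefore an immersion with area $O(\sigma^2)$ and energy $O(1/L)$.

Both sheets now contain the disc of radius $\rho$ in $P_1$, with normals $n_1$ and $-n_1$. Replace these two discs by the graphs of
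\[
\pm\la\arcosh\Bigl(\frac{|z|}\la\Bigr)\Bigl(1-\xi\Bigl(\frac{2|z|}\rho\Bigr)\Bigr),\qquad\la\le|z|\le\rho .
\]
For $|z|\le\rho/2$ the two graphs form a catenoid. It has zero energy, and its unit normal points to opposite sides of $P_1$ on the two graphs. For $\rho/2\le|z|\le\rho$ the functions tend to zero in $C^2$ as $\la\to0$. It suffices to choose first $\sigma$ small, then $L$ large, and then $\la$ small.
\end{proof}

Each neck lowers the Euler characteristic by $2$. As $\ep\to0$, the new immersions converge to $F$ as varifolds and their energies converge to $\cW(F)$.

\begin{cor}\label{cor:examples}
Let $F$ be the union of two round spheres meeting transversally. Every closed connected surface with even Euler characteristic has immersions $f_j$ which converge to $F$ as varifolds and satisfy $\cW(f_j)\to8\pi$.
\end{cor}

\begin{proof}
Insert necks at $k\ge1$ distinct points of the common circle. The resulting surface is connected and has $\chi=4-2k$. If we use the outer normals of both spheres at every neck, it is orientable. If $k\ge2$ and we reverse $\nu_2$ at exactly one neck, then a loop through that neck and back through another one reverses the normal, and the surface is non-orientable.
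\end{proof}

\end{document}
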